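# A monotonicity approach to multidimensional stability of large-amplitude shock profiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evans function methods establish the stability of weak shock profiles and reduce that of strong ones to a spectral condition. For systems in several space dimensions, that condition has mainly been checked by computation. Here we give a structural criterion for stability that places no restriction on the amplitude. It applies to viscous and relaxation systems with linear kinematics and a nonlinear stored energy, and requires that the Hessian of the energy increase, as a quadratic form, while the wave passes. Under this condition we prove spectral stability and nonlinear asymptotic stability in every dimension and for any number of equations. No hypothesis is made on the characteristic family or its multiplicity. As applications, we obtain three-dimensional stability of arbitrarily strong shock profiles in viscoelastic solids and in relaxing nonlinear dielectrics.

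## Section 1. Introduction

We study the stability of smooth planar shock profiles

$$
\bar U=(\bar\varepsilon,\bar w,\bar z)(x_1-st),\qquad \bar U(\pm\infty)=U_\pm,
\tag{1.1}
$$

of arbitrary amplitude, for systems on $\mathbb R^d$ of the form

$$
\varepsilon_t=\mathcal Dw,\qquad
w_t=-\mathcal D^*\big(W_\varepsilon(y)+B\varepsilon_t\big),\qquad
z_t=-R\,W_z(y),\qquad y:=(\varepsilon,z).
\tag{1.2}
$$

Here $\varepsilon\in\mathbb R^n$ is a strain, $w\in\mathbb R^m$ a velocity, $z\in\mathbb R^r$ a vector of internal variables ($r\ge0$), and $W$ the stored energy. The operator $\mathcal D=\sum_j\mathcal D_j\partial_j$ has constant real coefficients, adjoint $\mathcal D^*=-\sum_j\mathcal D_j^T\partial_j$, and symbol $i\mathcal D(\xi)=i\sum_j\xi_j\mathcal D_j$. The matrices $B\ge0$ and $R>0$ are constant and symmetric.

For $B>0$ this is a *viscous system*, and for $B=0$, $r>0$ it is a *relaxation system*. The choices $\mathcal D=\nabla$, $\operatorname{sym}\nabla$, $\operatorname{div}$ and $\operatorname{curl}$ give, respectively, finite-strain elasticity, small-strain elasticity, the multidimensional $p$-system and the nonlinear Maxwell equations.

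Under general hypotheses, nonlinear stability of a profile follows from an Evans function condition [ZH, Z.1, MZ, N]. Plaza and Zumbrun [PZ] verified this condition for weak viscous and relaxation profiles in one dimension, and singled out large amplitudes as the principal remaining problem. Weak profiles were also treated by Freistühler and Szmolyan, in one and in several dimensions [FS.1, FS.2]. For nonlinear multidimensional results on weak shocks, see [KZ, WW, HX, LLLY].

At large amplitude there are one-dimensional theorems for particular equations: isentropic gas dynamics and scalar viscoelasticity [MN, MM, VY, HH], hydraulic shocks [SYZ], and sufficiently strong ideal-gas shocks [Hu]. Vector viscoelasticity and multidimensional gas dynamics have been studied numerically [BLZ, HLZ]. In the relaxation case, even the high-frequency estimates needed to pass from spectral to nonlinear stability are delicate [Z.2]. Barker, Freistühler and Zumbrun [BFZ] asked whether a simple structural condition guarantees stability, and found that existence of a convex entropy does not. We give such a condition for (1.2).

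**Hypotheses.** Write $C(x_1-st):=W_{yy}(\bar y)$ and $C_+:=W_{yy}(y_+)$. We assume:

(H0) $s>0$, the profile and all its derivatives are bounded, and $W$ is smooth near the closure of the range of $\bar y$ (regularity).

(H1) The rank of $\mathcal D(\xi)$ is constant for $\xi\ne0$ (constant rank).

(H2) $C_+$ is positive definite on $\operatorname{Ran}\mathcal D(\xi)\times\mathbb R^r$ for each $\xi\neq0$ (hyperbolicity ahead of the shock).

(H3) $\partial_tC=-sC'\ge0$ as a symmetric matrix (stiffening).

In addition, we assume one of the following.

(V) $B>0$.

(R) $B=0$ and $C_+>0$. On the closure of the range of $\bar y$, the matrix $W_{z\varepsilon}$ is injective (every strain relaxes), and $s^2$ is not an eigenvalue of $Q:=\mathcal D_1^TW_{\varepsilon\varepsilon}\mathcal D_1$ (the profile is noncharacteristic).

The essential hypothesis is (H3). It is a matrix version of compressivity. For the $p$-system it holds for every shock profile as soon as $p'<0<p''$.

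**Definition 1.1.** As in [PZ], the profile is *strongly spectrally stable* if the linearization of (1.2) about $\bar U$ has no nonzero solution

$$
e^{\lambda t+i\tilde\xi\cdot\tilde x}\,U(x_1-st),\qquad U\in L^2(\mathbb R),
$$

with $\tilde\xi\in\mathbb R^{d-1}$, $\operatorname{Re}\lambda\ge0$ and $(\tilde\xi,\lambda)\ne(0,0)$. Here $\tilde x=(x_2,\dots,x_d)$.

**The basic idea.** To a perturbation at a fixed point $x$, a passing shock is a stiffness that varies in time. Consider the oscillator $u''+c(t)u=0$ with $c>0$ increasing. Its energy $u'^2+cu^2$ increases, but the Sonin–Pólya function $u^2+u'^2/c$ decreases [Sz, §7.31]. We use the same function with $c$ replaced by an operator, the compression of $C$ to compatible strains. Viscosity and relaxation both contribute with the favorable sign.

In one dimension, with one displacement and $r=0$, the resulting functional is the weighted antiderivative energy of Matsumura and Nishihara [MN], in the effective-velocity form of Vasseur and Yao [VY]. A related use of monotonicity in time goes back to Oleinik's uniqueness theorem [O]. For weak Navier–Stokes–Fourier shocks, Huang and Xu [HX] also use a negative-order norm defined by a variable-coefficient operator, together with time derivatives in the shock frame. The difference here is that the energy identity is exact in every dimension, and leaves no remainder to be absorbed by small amplitude.

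**Summary of the main results.** *Under (H0)–(H3) and either (V) or (R), the profile is strongly spectrally stable and nonlinearly asymptotically stable, whatever its amplitude and whatever the dimension.* The precise statements are Theorems 2.2, 3.1 and 4.1.

For $d\ge3$, the nonlinear results apply to all small perturbations in $L^1$ and a Sobolev space that respect the differential constraints of the system. For $d\le2$ they require a zero-mass condition. We assume neither strict hyperbolicity nor constant multiplicity.

The criterion is only sufficient. It does not cover the multidimensional Navier–Stokes equations of gas dynamics, whose kinematics are nonlinear. We prove time-integrated decay but no pointwise rate.

**Plan of the paper.** Section 2 contains the energy identity and the proof of spectral stability. Sections 3 and 4 treat nonlinear stability in the viscous and relaxation cases. In Section 5 we verify the hypotheses for several physical models.

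## Section 2. Energy framework

Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the $L^2$ norm and inner product. Constants implied by $\lesssim$ may depend on the profile but not on time.

**2.1. Constraints and potentials.** Define

$$
\mathcal X=\{u\in L^2:\hat u(\xi)\in\operatorname{Ran}\mathcal D(\xi)^T\},\qquad
\mathcal S=\{S\in L^2:\hat S(\xi)\in\operatorname{Ran}\mathcal D(\xi)\},
$$

and $\mathcal Y=\mathcal S\times L^2(\mathbb R^d;\mathbb R^r)$. Let $\Pi_0$ and $\Pi$ be the orthogonal projections onto $\mathcal S$ and $\mathcal Y$. They are Fourier multipliers, and $\mathcal D^*\Pi_0=\mathcal D^*$. By (H1), the nonzero singular values of $\mathcal D(\xi)$ are comparable to $|\xi|$. Hence

$$
|\xi||\hat u|\lesssim|\mathcal D(\xi)\hat u|\quad(u\in\mathcal X),\qquad
|\xi||\hat S|\lesssim|\mathcal D(\xi)^T\hat S|\quad(S\in\mathcal S).
\tag{2.1}
$$

By (H3), $C\ge C_+$ pointwise. So (H1), (H2) and Plancherel's theorem give a constant $c_+>0$, depending only on $C_+$ and $\mathcal D$, such that

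$$
\langle Cy,y\rangle\ge c_+\|y\|^2,\qquad y\in\mathcal Y.
\tag{2.2}
$$

From now on $U=(\varepsilon,w,z)$ and $y=(\varepsilon,z)$ denote *perturbations* of the profile. They satisfy

$$
\varepsilon_t=\mathcal Dw,\qquad w_t=-\mathcal D^*(\sigma+B\varepsilon_t),\qquad z_t=-R\zeta,\qquad(\sigma,\zeta)=Cy+f,
\tag{2.3}
$$

where

$$
f=W_y(\bar y+y)-W_y(\bar y)-Cy=O(|y|^2).
\tag{2.4}
$$

We call $U$ *admissible* if $\varepsilon\in\mathcal S$ and $w\in\mathcal X$. This property is preserved by (2.3). In elasticity it means that the strain is compatible, and for Maxwell's equations that the fields are divergence free.

Suppose that $U_0$ is admissible and $(\varepsilon_0,w_0)\in\dot H^{-1}$. By (2.1), there are unique $u_0\in\mathcal X$ and $\Psi_0=(\Sigma_0,\Theta_0)\in\mathcal Y$ with

$$
\mathcal Du_0=\varepsilon_0,\qquad\mathcal D^*(\Sigma_0+B\varepsilon_0)=-w_0,\qquad\Theta_0=-R^{-1}z_0.
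$$

They satisfy $\|(u_0,\Psi_0)\|\lesssim\|(\varepsilon_0,w_0)\|_{\dot H^{-1}}+\|y_0\|$. Given a solution of (2.3), set

$$
u=u_0+\int_0^tw\,dt',\qquad\Psi=(\Sigma,\Theta)=\Psi_0+\int_0^t\Pi(\sigma,\zeta)\,dt'.
$$

Then, with $A=C$,

$$
\varepsilon=\mathcal Du,\qquad z=-R\Theta,\qquad
w=u_t=-\mathcal D^*(\Sigma+B\varepsilon),\qquad\Psi_t=\Pi(Ay+f).
\tag{2.5}
$$

**2.2. The energy identity.** For use in Section 4 we allow a general coefficient $A$.

**Lemma 2.1.** *Let $A\in C^1([0,T];L^\infty)$ be symmetric, and suppose that $L:=\Pi A|_{\mathcal Y}$ is uniformly positive. Let $(u,\Psi)\in C^1([0,T];\mathcal X\times\mathcal Y)$ satisfy (2.5), with $y,f\in C([0,T];L^2)$. Put*

$$
\varphi=L^{-1}\Psi,\qquad\mathcal E=\|u\|^2+\langle L^{-1}\Psi,\Psi\rangle.
$$

*Then $\mathcal E$ is comparable to $\|(u,\Psi)\|^2$, and*

$$
\frac{d\mathcal E}{dt}+2\langle B\varepsilon,\varepsilon\rangle+2\langle R^{-1}z,z\rangle+\langle A_t\varphi,\varphi\rangle=2\operatorname{Re}\langle f,\varphi\rangle.
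\tag{2.6}
$$

*The same holds in $L^2(\mathbb R)$ if $A$ is independent of $\tilde x$ and $\partial_j$ is replaced by $i\xi_j$ for $j\ge2$.*

**Proof.** By Plancherel's theorem,

$$
\frac d{dt}\|u\|^2=-2\operatorname{Re}\langle\Sigma,\varepsilon\rangle-2\langle B\varepsilon,\varepsilon\rangle.
$$

Since $y\in\mathcal Y$, we have $\Psi_t=Ly+\Pi f$. Also $(L^{-1})_t=-L^{-1}\Pi A_tL^{-1}$. Therefore

$$
\frac d{dt}\langle L^{-1}\Psi,\Psi\rangle=-\langle A_t\varphi,\varphi\rangle+2\operatorname{Re}\langle y,\Psi\rangle+2\operatorname{Re}\langle f,\varphi\rangle.
$$

Finally, $\langle y,\Psi\rangle=\langle\varepsilon,\Sigma\rangle-\langle R^{-1}z,z\rangle$. Adding the two identities gives (2.6). ∎

In particular, solutions of the linearized equations obey

$$
\|u(t)\|^2+2\int_0^t\big(\langle B\varepsilon,\varepsilon\rangle+\langle R^{-1}z,z\rangle\big)\,dt'\le\|u_0\|^2+c_+^{-1}\|\Psi_0\|^2 .
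$$

The constant $c_+$ does not depend on the amplitude of the shock.

**2.3. Spectral stability.**

**Theorem 2.2.** *Under (H0)–(H3) and either (V) or (R), the profile is strongly spectrally stable.*

**Proof.** Let $U$ be as in Definition 1.1. Put $\xi=(\xi_1,\tilde\xi)$ and $\omega=\lambda-is\xi_1$. Taking the Fourier transform in $x_1$, with $(\sigma,\zeta)=Cy\in L^2$, gives

$$
\omega\hat\varepsilon=i\mathcal D(\xi)\hat w,\qquad
\omega\hat w=i\mathcal D(\xi)^T(\hat\sigma+\omega B\hat\varepsilon),\qquad
\omega\hat z=-R\hat\zeta.
$$

Since $\omega\ne0$ almost everywhere, $U$ is admissible. Define

$$
\hat u=\hat w/\omega,\qquad\hat\Sigma=\Pi_0\hat\sigma/\omega,\qquad\Theta=-R^{-1}z.
$$

Then $i\mathcal D(\xi)\hat u=\hat\varepsilon$ and $i\mathcal D(\xi)^T(\hat\Sigma+B\hat\varepsilon)=\hat w$. By (2.1),

$$
|\omega|\big(|\hat u|+|\hat\Sigma|\big)\le|\hat w|+|\hat\sigma|,\qquad
|\xi|\big(|\hat u|+|\hat\Sigma|\big)\lesssim|\hat w|+(1+|\xi|)|\hat\varepsilon|.
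$$

Because $(\tilde\xi,\lambda)\ne(0,0)$, the quantity $|\omega|+|\xi|$ is bounded below for $\xi_1\in\mathbb R$. Hence $u,\Sigma\in L^2(\mathbb R)$.

It follows that $e^{\lambda t}(u,\Psi)(x_1-st)$ satisfies the hypotheses of Lemma 2.1, with $A=C$ and $f=0$. By translation, its energy is $e^{2t\operatorname{Re}\lambda}\mathcal E(0)$, which is nondecreasing. So (2.6) and (H3) force $B\varepsilon=0$ and $z=0$.

In case (V) this gives $\varepsilon=0$. In case (R), $z=0$ implies $0=\zeta=C_{z\varepsilon}\varepsilon$, so again $\varepsilon=0$. Now (2.1) gives $u=0$, and hence $w=0$. ∎

**Remark 2.3.** Both proofs are unchanged if the linearized viscous stress is $(B\varepsilon)_t$ with $B=B(x_1-st)$ bounded and positive. This includes the one-dimensional isentropic Navier–Stokes equations in Lagrangian coordinates, with any positive density-dependent viscosity. So Theorem 2.2 contains the spectral form of the results of [VY, HH].

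## Section 3. Nonlinear stability for viscous systems

In this section and the next, $k$ is a fixed integer with $k>d/2+1$.

**Theorem 3.1.** *Assume (H0)–(H3) and (V). There is $\delta_0>0$ with the following property. If $U_0$ is admissible and*

$$
\delta:=\|U_0\|_{H^k}+\|(\varepsilon_0,w_0)\|_{\dot H^{-1}}\le\delta_0,
$$

*then (1.2) has a unique global solution $\bar U+U$ with $U(0)=U_0$, $U\in C([0,\infty);H^k)$ and $\varepsilon_t\in L^2_{\rm loc}([0,\infty);H^k)$. Moreover,*

$$
\sup_{t\ge0}\|U(t)\|_{H^k}^2+\int_0^\infty\|U(t)\|_{H^k}^2\,dt\lesssim\delta^2,
\tag{3.1}
$$

*and $U(t)\to0$ as $t\to\infty$ in $H^{k'}$ for every $k'<k$, hence in $W^{1,\infty}$.*

**Remark 3.2.** For $d\ge3$ we have $L^1\cap L^2\subset\dot H^{-1}$, so there is no restriction on the mass of the perturbation. For $d\le2$, an $L^2$ function belongs to $\dot H^{-1}$ if it has integral zero and is integrable against $1+|x|$.

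**Proof of Theorem 3.1.** *Local existence.* Given $y$ small in $C([0,T];H^k)$, define $(\sigma,\zeta)$ by (2.3)–(2.4) and solve the constant-coefficient equation

$$
w_t+\mathcal D^*B\mathcal Dw=-\mathcal D^*\sigma.
$$

Its solution satisfies

$$
\|w\|_{L^\infty_tH^k}+\|\mathcal Dw\|_{L^2_tH^k}\lesssim\|w_0\|_{H^k}+T^{1/2}\|\sigma\|_{L^\infty_tH^k}.
$$

Thus $y\mapsto y_0+\int_0^t(\mathcal Dw,-R\zeta)\,dt'$ is a contraction for small $T$. The existence time is uniform for small $H^k$ data, so it suffices to prove (3.1) a priori on an interval $[0,T]$.

Put

$$
M=\sup_{[0,T]}\|y\|_{H^k},\qquad J=\int_0^T\|y\|_{H^k}^2\,dt,\qquad\Lambda=\delta^2+J^2+MJ,
$$

and suppose that $M$ is small. Then $\|f\|_{H^k}\lesssim\|y\|_{H^k}^2$.

*Lowest order.* Lemma 2.1, (H3) and (V) give

$$
\mathcal E'+c\|y\|^2\lesssim\|y\|_{H^k}^2\,\mathcal E^{1/2}.
$$

Integrating and using Young's inequality, we find

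$$
\sup_{[0,T]}\mathcal E+\int_0^T\|y\|^2\,dt\lesssim\delta^2+J^2.
\tag{3.2}
$$

*Higher order.* We show by induction on $j=0,\dots,k$ that

$$
\sup_{[0,T]}\|U\|_{H^j}^2+\int_0^T\big(\|y\|_{H^j}^2+\|\varepsilon_t\|_{H^j}^2\big)\,dt\lesssim\Lambda.
\tag{3.3}
$$

First, (3.3) follows once we know that $\int_0^T\|y\|_{H^j}^2\,dt\lesssim\Lambda$. Indeed, for $|\beta|\le j$,

$$
\frac12\frac d{dt}\|\partial^\beta w\|^2+\langle B\partial^\beta\varepsilon_t,\partial^\beta\varepsilon_t\rangle=-\langle\partial^\beta\sigma,\partial^\beta\varepsilon_t\rangle.
\tag{3.4}
$$

Since $\|(\sigma,\zeta)\|_{H^j}\lesssim\|y\|_{H^j}+M\|y\|_{H^k}$, this bounds the terms in $w$ and $\varepsilon_t$. The supremum of $\|y\|_{H^j}^2$ is then bounded by integrating its derivative, using $y_t=(\varepsilon_t,-R\zeta)$. In particular, (3.2) gives the case $j=0$.

Now let $1\le j\le k$, and assume (3.3) at order $j-1$. From (2.3) and $u_t=w$,

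$$
\begin{aligned}
&\frac d{dt}\Big[\langle\partial^\beta w,\partial^\beta u\rangle+\tfrac12\langle B\partial^\beta\varepsilon,\partial^\beta\varepsilon\rangle+\tfrac12\langle R^{-1}\partial^\beta z,\partial^\beta z\rangle\Big]\\
&\qquad+\langle\partial^\beta(Cy+f),\partial^\beta y\rangle=\|\partial^\beta w\|^2.
\end{aligned}
\tag{3.5}
$$

For $|\beta|=j$, (2.1) and one integration by parts give

$$
\|\partial^\beta w\|\lesssim\|\varepsilon_t\|_{H^{j-1}},\qquad
|\langle\partial^\beta w,\partial^\beta u\rangle|\lesssim\|w\|_{H^{j-1}}\|\nabla^j\varepsilon\|.
$$

Since $\partial^\beta y\in\mathcal Y$, (2.2) gives

$$
\langle\partial^\beta(Cy),\partial^\beta y\rangle\ge\tfrac12c_+\|\partial^\beta y\|^2-K\|y\|_{H^{j-1}}^2
$$

for some constant $K$. The term in $f$ has time integral $O(MJ)$.

Sum (3.5) over $|\beta|=j$ and integrate. At the final time, the mixed term is absorbed by the term in $B$, at a cost $O(\|w\|_{H^{j-1}}^2)$. The induction hypothesis now gives $\int_0^T\|\nabla^jy\|^2\,dt\lesssim\Lambda$. This proves (3.3).

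*Conclusion.* For $j=k$ we obtain $M^2+J\lesssim\delta^2+J^2+MJ$. By continuity in $T$, it follows that $M^2+J\lesssim\delta^2$ when $\delta$ is small. Hence the solution is global and $\Lambda\lesssim\delta^2$.

The integral of $\|\nabla w\|_{H^{k-1}}^2$ is bounded by (2.1) and (3.3). That of $\|w\|^2$ is bounded by (3.5) with $\beta=0$, together with (3.2) and (3.3). This proves (3.1).

Finally, $\|U\|^2$ is integrable in time, and so is its derivative, by (3.3) and (3.4). Thus $\|U(t)\|\to0$, and interpolation with (3.1) completes the proof. ∎

**Remark 3.3.** This proof does not use the form (1.1). It applies to any smooth solution with bounded derivatives, planar or not, whose Hessian is nondecreasing in time and satisfies (2.2) initially.

## Section 4. Nonlinear stability for relaxation systems

**Theorem 4.1.** *Assume (H0)–(H3) and (R). There is $\delta_0>0$ with the following property. If $U_0$ is admissible and*

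$$
\delta:=\|U_0\|_{H^{k+1}}+\|(\varepsilon_0,w_0)\|_{\dot H^{-1}}\le\delta_0,
$$

*then (1.2) has a unique global solution $\bar U+U$ with $U(0)=U_0$ and $U\in C([0,\infty);H^{k+1})$. It satisfies (3.1), and $U(t)\to0$ in $H^{k'}$ for every $k'<k$.*

The equations are now quasilinear hyperbolic. The usual high-order energy estimate contains a term proportional to $C_t$, of top order and unfavorable sign, which is not small. We avoid it by applying Lemma 2.1 at every order, using the fields

$$
Z_1=\partial_t+s\partial_1,\qquad Z_j=\partial_j\quad(j\ge2).
$$

These annihilate functions of $x_1-st$. Normal derivatives are then recovered from the equations, as for noncharacteristic boundary problems. We write

$$
|\!|\!|U|\!|\!|^2=\sum_{|\gamma|\le k}\|\partial_{t,x}^\gamma U\|^2.
$$

**4.1. Recovery of the full norm.** In the next lemma $f$ is an arbitrary forcing term. Part (ii) is a compensating estimate in the spirit of Kawashima [Kaw].

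**Lemma 4.2.** *Assume (H0)–(H3) and (R). Let $U,f\in C^0_tH^1\cap C^1_tL^2$ satisfy (2.3), and let $(u,\Psi)$ satisfy (2.5) with $A=C$. Then:*

(i) $\displaystyle\|U\|\lesssim\sum_{|\alpha|\le1}\|Z^\alpha(u,\Psi)\|+\|f\|$.

(ii) *There are a function $F(t)$ with $|F|\lesssim\|U\|(\|z\|+\|u\|)$ and a constant $K$ such that*

$$
\|U\|^2\le F'+K\Big(\sum_{|\alpha|\le1}\|Z^\alpha z\|^2+\|f\|^2\Big).
$$

(iii) *If $U$ and $f$ have $k$ space-time derivatives in $C^0_tL^2$, then*

$$
|\!|\!|U|\!|\!|\lesssim\sum_{|\alpha|\le k}\|Z^\alpha U\|+|\!|\!|f|\!|\!|.
$$

**Proof.** Introduce the normal fluxes

$$
p=sw+\mathcal D_1^T\sigma,\qquad q=s\varepsilon+\mathcal D_1w.
$$

Equations (2.3) become

$$
\partial_1p=Z_1w-\sum_{j\ge2}\mathcal D_j^TZ_j\sigma,\qquad
\partial_1q=Z_1\varepsilon-\sum_{j\ge2}\mathcal D_jZ_jw,\qquad
s\partial_1z=Z_1z+R\zeta.
\tag{4.1}
$$

Writing $f=(f^\varepsilon,f^z)$, we also have

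$$
(s^2-Q)w=sp-\mathcal D_1^TC_{\varepsilon\varepsilon}q-s\mathcal D_1^T(C_{\varepsilon z}z+f^\varepsilon),\qquad s\varepsilon=q-\mathcal D_1w.
$$

Hence, by (R),

$$
U=G_1p+G_2q+G_3z+G_4f,
\tag{4.2}
$$

where the matrices $G_i$ depend only on $x_1-st$ and are bounded together with all their derivatives.

(i) Denote the right side of (i) by $\eta$. Then $\|z\|\lesssim\eta$. Since $\varepsilon=\mathcal Du$ and $w=u_t$,

$$
q=\mathcal D_1Z_1u+s\sum_{j\ge2}\mathcal D_jZ_ju,
$$

so $\|q\|\lesssim\eta$.

Next, $w=-\mathcal D^*\Sigma$ gives $\|Z^\alpha w\|_{H^{-1}}\lesssim\eta$ for $|\alpha|\le1$. The formula $\sigma=C_{\varepsilon\varepsilon}\mathcal Du+C_{\varepsilon z}z+f^\varepsilon$ gives

$$
\|\sigma\|_{H^{-1}}+\sum_{j\ge2}\|Z_j\sigma\|_{H^{-1}}\lesssim\eta.
$$

Thus $p$ and $\partial_jp$, $j\ge2$, are $O(\eta)$ in $H^{-1}$. By (4.1), so is $\partial_1p$. Since $\|p\|^2=\|p\|_{H^{-1}}^2+\|\nabla p\|_{H^{-1}}^2$, we obtain $\|p\|\lesssim\eta$. Now (i) follows from (4.2).

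(ii) Set $g=\sum_{|\alpha|\le1}\|Z^\alpha z\|+\|f\|$ and $P=R^{-1}C_{z\varepsilon}$. Call a quantity *negligible* if it has the form

$$
\frac d{dt}F_1+O\big(g(g+\|U\|)\big),\qquad|F_1|\lesssim\|z\|\|U\|.
$$

Pairing the equation for $z$ with $-P\varepsilon$ gives

$$
\|C_{z\varepsilon}\varepsilon\|^2=-\frac d{dt}\langle z,P\varepsilon\rangle+\langle z,P\mathcal Dw\rangle+O(g\|\varepsilon\|).
\tag{4.3}
$$

We claim that $\langle z,P\mathcal Dw\rangle$ is negligible. The terms containing $\partial_jw$, $j\ge2$, are negligible after an integration by parts. In the term containing $\partial_1w$, substitute (4.2).

For the contributions of $z$ and $f$, integrate by parts in $x_1$. They are negligible because (4.1) gives $\|\partial_1z\|\lesssim g+\|U\|$.

For the contributions of $p$ and $q$, the terms in which $\partial_1$ falls on $G_1$ or $G_2$ are negligible, since $\|(p,q)\|\lesssim g+\|U\|$. By (4.1), the remaining terms have the form $\langle Gz,Z_jv\rangle$, with $G=G(x_1-st)$ bounded and $v$ one of $\varepsilon,w,\sigma$. For $j\ge2$ we integrate by parts. For $j=1$ only $v=\varepsilon$ and $v=w$ occur, and

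$$
\langle Gz,Z_1v\rangle=\frac d{dt}\langle Gz,v\rangle-\langle GZ_1z,v\rangle.
$$

This proves the claim.

By (4.3) and the injectivity of $C_{z\varepsilon}$, $\|\varepsilon\|^2$ is therefore bounded above by a negligible quantity. Moreover,

$$
\|w\|^2=\frac d{dt}\langle w,u\rangle+\langle\sigma,\varepsilon\rangle=\frac d{dt}\langle w,u\rangle+O(\|\varepsilon\|^2+g^2).
$$

Add a large multiple of the bound for $\|\varepsilon\|^2$ to this identity, and use $\|z\|\le g$. Absorbing $g\|U\|$ by Young's inequality gives (ii).

(iii) By (4.1) and (4.2), $\partial_1U$ is a linear combination of $U$, $Z_jU$, $f$, $Z_jf$ and $\partial_1f$, with coefficients depending only on $x_1-st$. Induction on $l$ then bounds $\partial_1^lZ^\alpha U$ for $l+|\alpha|\le k$. Since $\partial_t=Z_1-s\partial_1$, this proves (iii). ∎

**4.2. Proof of Theorem 4.1.** By (R) and (H3), $W_{yy}$ is uniformly positive near the profile, and it symmetrizes (1.2). We use the standard local theory of symmetric hyperbolic systems [M, Ch. 2], which is unaffected by the smooth bounded background. It gives a unique solution

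$$
U\in\bigcap_{l\le k+1}C^l([0,T];H^{k+1-l}).
$$

This solution continues as long as it remains small in $L^\infty$ and bounded in $W^{1,\infty}$. Since $k>d/2+1$, an a priori bound in $H^k$ is enough.

By (2.1) and (2.5), $Z^\alpha(u,\Psi)\in C^1([0,T];\mathcal X\times\mathcal Y)$ for $|\alpha|\le k+1$. Set

$$
\mathcal G=\sum_{|\alpha|\le k+1}\|Z^\alpha z\|^2,\qquad N=|\!|\!|U|\!|\!|^2+\mathcal G,
$$

and suppose that $N$ is small on $[0,T]$. We have $u_t=w$ and $\Sigma_t=\Pi_0\sigma$. Also (2.1) bounds $\nabla u$ by $\varepsilon$ and $\nabla\Sigma$ by $w$. Therefore

$$
\|Z^\alpha(u,\Psi)\|^2\lesssim N,\qquad1\le|\alpha|\le k+1.
\tag{4.4}
$$

*Tangential estimates.* Let $\tilde C=W_{yy}(\bar y+y)$. For $1\le|\alpha|\le k+1$,

$$
Z^\alpha(\sigma,\zeta)=\tilde CZ^\alpha y+f_\alpha.
$$

Since $Z_j\bar y=0$, the remainder $f_\alpha$ contains no linear terms. It is a sum of bounded multiples of products

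$$
Z^{\alpha_1}y\cdots Z^{\alpha_l}y,\qquad l\ge2,\quad1\le|\alpha_i|\le k,\quad\sum_i|\alpha_i|=|\alpha|.
$$

As $k>d/2+1$, the Sobolev product inequalities give $\|f_\alpha\|\lesssim N$. By (2.4), also $|\!|\!|f|\!|\!|\lesssim N$. Furthermore, by (H3),

$$
\tilde C_t=C_t+O(|y|+|y_t|)\ge-KN^{1/2}I.
$$

Apply Lemma 2.1 to $(u,\Psi)$ with $A=C$. For $1\le|\alpha|\le k+1$, apply it to $Z^\alpha(u,\Psi)$ with $A=\tilde C$ and forcing $f_\alpha$. Let $\Gamma$ be the sum of the resulting energies, so that $\Gamma$ is comparable to $\sum_{|\alpha|\le k+1}\|Z^\alpha(u,\Psi)\|^2$. Using (4.4) to estimate the terms in $\tilde C_t$, we obtain

$$
\Gamma'+c\,\mathcal G\lesssim(\Gamma^{1/2}+N^{1/2})N,\qquad\Gamma(0)+N(0)\lesssim\delta^2.
\tag{4.5}
$$

*Closing the estimates.* For $|\alpha|\le k$, the function $Z^\alpha U$ solves the linear system (2.3) with forcing $Z^\alpha f$ and potentials $Z^\alpha(u,\Psi)$. Parts (i) and (iii) of Lemma 4.2 give $N\lesssim\Gamma+N^2$. Since $N$ is small,

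$$
N\lesssim\Gamma.
\tag{4.6}
$$

Parts (ii) and (iii) give, after absorbing $\int_0^TN^2\,dt$,

$$
\int_0^TN\,dt\lesssim\int_0^T\mathcal G\,dt+\sup_{[0,T]}\Gamma.
\tag{4.7}
$$

Combining (4.5)–(4.7), we find

$$
\sup_{[0,T]}(\Gamma+N)+\int_0^TN\,dt\lesssim\delta^2+\Big(\sup_{[0,T]}\Gamma\Big)^{1/2}\int_0^TN\,dt.
$$

For small $\delta$, a continuity argument bounds the left side by a multiple of $\delta^2$. This proves global existence and (3.1).

Both $\|U\|^2$ and its derivative are $O(N)$, hence integrable. So $\|U(t)\|\to0$, and interpolation finishes the proof. ∎

## Section 5. Applications

**5.1. Viscous profiles.** The following proposition supplies profiles of every amplitude. Although they have a single polarization, the perturbations in Theorem 3.1 may have any polarization and any direction of propagation.

**Proposition 5.1.** *Let $r=0$, and assume (H1), (H2) and (V). Let $e\in\mathbb R^m$ be a unit vector with $E:=\mathcal D_1e\ne0$. Suppose that $W$ is smooth near the segment $\varepsilon_++aE$, $0\le a\le a_-$, and that on this segment*

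$$
\mathcal D_1^TBE=\beta e,\qquad
\mathcal D_1^T\big(W_\varepsilon(\varepsilon_++aE)-W_\varepsilon(\varepsilon_+)\big)=g(a)e,\qquad g''>0.
$$

*Suppose also that $W_{\varepsilon\varepsilon}(\varepsilon_++aE)$ is nondecreasing in $a$. Then there is a profile joining $\varepsilon_++a_-E$ to $\varepsilon_+$, with $s^2=g(a_-)/a_-$, to which Theorems 2.2 and 3.1 apply.*

**Proof.** We have $\beta=BE\cdot E>0$ and $g'(0)=C_+E\cdot E>0$. The substitution $\bar\varepsilon=\varepsilon_++aE$, $\bar w=-sae$ reduces (1.2) to

$$
s\beta a'=g(a)-s^2a.
$$

The right side vanishes at $0$ and $a_-$, and is negative between them. So there is a solution decreasing from $a_-$ to $0$, and it satisfies (H0) and (H3). ∎

*Compressive shocks in small-strain solids.* Take $\mathcal D=\operatorname{sym}\nabla$, any isotropic $B>0$, and

$$
W_0(\varepsilon)=h(\operatorname{tr}\varepsilon)+\mu|\operatorname{dev}\varepsilon|^2,\qquad\mu>0,\quad h''>0,\quad h'''<0.
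\tag{5.1}
$$

With $\varepsilon_+=0$ and $e=-e_1$, the derivative of the Hessian with respect to $a$ is $-h'''(-a)\,I\otimes I\ge0$. So the longitudinal compressive profiles of all amplitudes are stable. The same computation with $\mathcal D=\operatorname{div}$ covers every shock of the multidimensional viscous $p$-system with $p'<0<p''$.

*Tensile shocks at finite strain.* Take $d\le3$, $\mathcal D=\nabla$, $B=\nu\,\mathrm{Id}$ and

$$
W(F)=\psi(|F|^2/2),\qquad\psi'>0,\quad\psi''>0,\quad\psi'''\ge0.
$$

Adding a multiple of the null Lagrangian $\det F$ makes $F=I$ stress free, without changing the equations of motion. Along $F=I+aE$, with $E=e_1\otimes e_1$,

$$
\frac d{da}W_{FF}=\psi''\big[(1+a)\,\mathrm{Id}+E\otimes F+F\otimes E\big]+(1+a)\psi'''\,F\otimes F.
$$

The bracket is bounded below by $2(1+a)-|F|$, which is positive because $|F|^2=(1+a)^2+d-1$. Hence the longitudinal tensile profiles of all amplitudes are stable.

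**5.2. Relaxation profiles.**

*Solids with fading memory.* With $W_0$ as in (5.1), take $B=0$ and

$$
W=W_0(\varepsilon)-\varepsilon\cdot z+\frac{|z|^2}{2\kappa},\qquad R=\frac\kappa\tau I,
$$

where $\tau>0$ and $0<\kappa I<(W_0)_{\varepsilon\varepsilon}(0)$. Then $z_t=(\kappa\varepsilon-z)/\tau$, which is an exponential memory law. For weak one-dimensional waves in materials with memory, see [L].

Let $e=-e_1$, and let $E$ and $g$ be as in Proposition 5.1 for $W_0$. The substitution $\bar\varepsilon=aE$, $\bar w=-sae$, $\bar z=(g(a)-s^2a)E$ gives

$$
s\tau\big(g'(a)-s^2\big)a'=g(a)-(s^2+\kappa)a,\qquad s^2=\frac{g(a_-)}{a_-}-\kappa.
$$

There is a smooth decreasing profile whenever $s^2<g'(0)$, that is, up to the threshold at which a subshock forms. The eigenvalues of $Q$ are $g'(a)$ and, for $d\ge2$, $\mu$. Also $W_{z\varepsilon}=-I$, and (H3) holds as for (5.1). Theorems 2.2 and 4.1 therefore apply throughout this range, except possibly at the single speed $s^2=\mu$.

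*Electromagnetic shocks.* In $\mathbb R^3$, consider Maxwell's equations coupled to the Landau–Khalatnikov law for the polarization:

$$
\mathbf D_t=\operatorname{curl}\mathbf H,\qquad\mathbf H_t=-\operatorname{curl}\mathbf E,\qquad
\tau\mathbf P_t=\mathbf E-\Phi_{\mathbf P}(\mathbf P),\qquad\mathbf E=\mathbf D-\mathbf P.
\tag{5.2}
$$

Here $\Phi=\frac\alpha2|\mathbf P|^2+\frac\beta4|\mathbf P|^4$, with $\alpha,\beta,\tau>0$. This is (1.2) with $\mathcal D=\operatorname{curl}$, $(\varepsilon,w,z)=(\mathbf D,\mathbf H,\mathbf P)$, $B=0$, $R=\tau^{-1}I$ and

$$
W=\tfrac12|\mathbf D-\mathbf P|^2+\Phi(\mathbf P).
$$

**Corollary 5.2.** *For every $0\le b_+<b_-$, system (5.2) has a smooth shock profile whose polarization passes from $b_-e_2$ at $-\infty$ to $b_+e_2$ at $+\infty$. This profile is strongly spectrally stable. It is nonlinearly asymptotically stable under perturbations that are small in $L^1\cap H^4(\mathbb R^3)$ and keep $\mathbf D$ and $\mathbf H$ divergence free.*

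**Proof.** Put $\phi(b)=\alpha b+\beta b^3$, and define $\kappa>0$ and $s\in(0,1)$ by

$$
\kappa=\frac{\phi(b_-)-\phi(b_+)}{b_--b_+}=\frac{s^2}{1-s^2}.
$$

Take

$$
\mathbf P=be_2,\qquad\mathbf E=\big(\phi(b_+)+\kappa(b-b_+)\big)e_2,\qquad\mathbf H=s(1+\kappa)(b-b_+)e_3.
$$

Maxwell's equations hold, and the last equation of (5.2) becomes

$$
s\tau b'=\phi(b)-\phi(b_+)-\kappa(b-b_+).
$$

Since $\phi$ is strictly convex for $b\ge0$, there is a solution decreasing from $b_-$ to $b_+$.

The only nonconstant part of $W_{yy}$ is

$$
\Phi_{\mathbf P\mathbf P}=(\alpha+\beta b^2)I+2\beta b^2\,e_2\otimes e_2,
$$

which increases with $b$. So (H3) holds. The energy $W$ is strictly convex, the symbol of curl has rank two, and $W_{z\varepsilon}=-I$. The eigenvalues of $Q$ are $0,1,1$, none of which equals $s^2$. Theorem 2.2 applies, and so does Theorem 4.1 with $k=3$, by Remark 3.2. ∎

The corollary includes shocks entering an unpolarized medium, $b_+=0$. There the two polarizations have the same speed ahead of the shock, so that both strict hyperbolicity and genuine nonlinearity fail.

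## References

[BFZ] B. Barker, H. Freistühler and K. Zumbrun, *Convex entropy, Hopf bifurcation, and viscous and inviscid shock stability*, Arch. Ration. Mech. Anal. 217 (2015) 309–372.

[BLZ] B. Barker, M. Lewicka and K. Zumbrun, *Existence and stability of viscoelastic shock profiles*, Arch. Ration. Mech. Anal. 200 (2011) 491–532.

[FS.1] H. Freistühler and P. Szmolyan, *Spectral stability of small shock waves*, Arch. Ration. Mech. Anal. 164 (2002) 287–309.

[FS.2] H. Freistühler and P. Szmolyan, *Spectral stability of small-amplitude viscous shock waves in several space dimensions*, Arch. Ration. Mech. Anal. 195 (2010) 353–373.

[HH] L. He and F. Huang, *Nonlinear stability of large amplitude viscous shock wave for general viscous gas*, J. Differential Equations 269 (2020) 1226–1242.

[HX] F. Huang and L. Xu, *Nonlinear stability of planar shock waves for the Navier–Stokes–Fourier equations in $\mathbb R^3$*, arXiv:2611.11383.

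[Hu] J. Humpherys, *Spectral stability for strong ideal-gas shock layers*, arXiv:2610.22660.

[HLZ] J. Humpherys, G. Lyng and K. Zumbrun, *Multidimensional stability of large-amplitude Navier–Stokes shocks*, Arch. Ration. Mech. Anal. 226 (2017) 923–973.

[Kaw] S. Kawashima, *Systems of a hyperbolic–parabolic composite type, with applications to the equations of magnetohydrodynamics*, thesis, Kyoto University (1983).

[KZ] B. Kwon and K. Zumbrun, *Asymptotic behavior of multidimensional scalar relaxation shocks*, arXiv:0809.4084.

[LLLY] C. Li, M. Li, Y. Li and M. Yang, *Nonlinear stability of planar viscous shocks for the compressible Navier–Stokes equations in the whole space*, arXiv:2612.33893.

[L] T.-P. Liu, *Nonlinear waves for viscoelasticity with fading memory*, J. Differential Equations 76 (1988) 26–46.

[M] A. Majda, *Compressible fluid flow and systems of conservation laws in several space variables*, Springer, New York (1984).

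[MZ] C. Mascia and K. Zumbrun, *Stability of large-amplitude shock profiles of general relaxation systems*, SIAM J. Math. Anal. 37 (2005) 889–913.

[MM] A. Matsumura and M. Mei, *Nonlinear stability of viscous shock profile for a non-convex system of viscoelasticity*, Osaka J. Math. 34 (1997) 589–603.

[MN] A. Matsumura and K. Nishihara, *On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas*, Japan J. Appl. Math. 2 (1985) 17–25.

[N] T. Nguyen, *Stability of multi-dimensional viscous shocks for symmetric systems with variable multiplicities*, Duke Math. J. 150 (2009) 577–614.

[O] O. A. Oleinik, *On the uniqueness of the generalized solution of the Cauchy problem for a non-linear system of equations occurring in mechanics*, Uspekhi Mat. Nauk 12 (1957), no. 6, 169–176.

[PZ] R. Plaza and K. Zumbrun, *An Evans function approach to spectral stability of small-amplitude shock profiles*, Discrete Contin. Dyn. Syst. 10 (2004) 885–924; arXiv:math/0205180.

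[SYZ] A. Sukhtayev, Z. Yang and K. Zumbrun, *Spectral stability of hydraulic shock profiles*, arXiv:1810.01490.

[Sz] G. Szegő, *Orthogonal polynomials*, 4th ed., Amer. Math. Soc., Providence (1975).

[VY] A. Vasseur and L. Yao, *Nonlinear stability of viscous shock wave to one-dimensional compressible isentropic Navier–Stokes equations with density dependent viscous coefficient*, Commun. Math. Sci. 14 (2016) 2215–2228.

[WW] T. Wang and Y. Wang, *Nonlinear stability of planar viscous shock wave to three-dimensional compressible Navier–Stokes equations*, J. Eur. Math. Soc. 28 (2026) 505–557.

[Z.1] K. Zumbrun, *Multidimensional stability of planar viscous shock waves*, in: Advances in the theory of shock waves, Birkhäuser, Boston (2001) 307–516.

[Z.2] K. Zumbrun, *Pseudodifferential damping estimates and stability of relaxation shocks*, arXiv:2407.14484.

[ZH] K. Zumbrun and P. Howard, *Pointwise semigroup methods and stability of viscous shock waves*, Indiana Univ. Math. J. 47 (1998) 741–871.
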